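\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{df}[thm]{\bf Definition}
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{rem}[thm]{\bf Remark}
\newtheorem{ex}[thm]{\bf Example}
\numberwithin{equation}{section}
\newcommand{\pf}{\noindent{\bfseries Proof. }}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ov}{\overline}
\newcommand{\td}{\widetilde}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\pr}[2]{\langle #1,#2^\vee\rangle}

\begin{document}
\title[A subtraction-free graded Blattner formula]
{A subtraction-free graded Blattner formula for classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

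\begin{abstract}
We give a subtraction-free formula for the multiplicities of $K$-types in the cohomologically induced unitary modules $A_{\mf q}(\la)$, graded by the Hodge filtration. It holds for all classical real groups and for four exceptional ones. The alternating sum in the generalized Blattner formula is replaced by a count of piecewise linear paths and of chains of parameters attached to orbits on flag varieties.
\end{abstract}

\maketitle

\section{Introduction}

Let $G_\R$ be a connected linear semisimple Lie group with complexified Cartan decomposition $\mf g=\mf k\oplus\mf p$, and let $K$ be the complexification of a maximal compact subgroup. Fix a maximal torus $T\subset K$ and a system of positive roots, with Weyl group $W_K$ and half sum $\rho_K$. Let $V_\mu$ denote the irreducible $K$-module with highest weight $\mu$.

Let $\mf q=\mf l\oplus\mf u$ be the parabolic subalgebra of $\mf g$ defined by a dominant cocharacter of $T$. Let $\la$ be a unitary character of the corresponding real Levi subgroup, and suppose that its restriction to $T$, also denoted by $\la$, has non-negative inner product with the weights of $\mf u$. Cohomological induction attaches to these data an irreducible unitary module $A_{\mf q}(\la)$. These modules include the discrete series. They exhaust the irreducible unitary representations that have the infinitesimal character of a finite-dimensional one \cite{VZ,Sa}.

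Write $\prod_\beta(1-te^\beta)^{-1}=\sum_\gamma \mc P_t(\gamma)e^\gamma$, where $\beta$ runs over the weights of $\mf u\cap \mf p$, and let $2\rho(\mf u\cap\mf p)$ be the sum of these weights. Put
\begin{equation}\label{eq:Blattner}
B^{\mf q,\la}_\mu(t)=\sum_{w\in W_K}(-1)^{\ell(w)}\,
\mc P_t\big(w(\mu+\rho_K)-\rho_K-\la-2\rho(\mf u\cap\mf p)\big).
\end{equation}
The generalized Blattner formula says that $B^{\mf q,\la}_\mu(1)$ is the multiplicity of $V_\mu$ in $A_{\mf q}(\la)$ \cite{HS}, \cite[\S6]{VZ}. By the vanishing theorem of Davis and Vilonen \cite{DV}, the coefficient of $t^d$ is the multiplicity of $V_\mu$ in the $d$-th graded piece of the Hodge filtration, counted from the lowest one.

The signs in \eqref{eq:Blattner} make it hard to see even which $K$-types occur. The formula has been studied through generating functions \cite{WZ}, residues \cite{BV}, and, for tempered representations, indices on reduced spaces \cite{HSY}. Positive rules are known for several related multiplicities. Jang and Kwon \cite{JK} gave one for the branching from ${\rm GL}_n$ to ${\rm O}_n$ and applied it to generalized exponents, following Lecouvey and Lenart \cite{LL}. Frohmader \cite{Fr} treated the graded $K$-types of the nilpotent cone for ${\rm GL}_n$ over $\R$, $\C$ and $\mathbb H$. For complex groups, \eqref{eq:Blattner} is a generalized Kostka--Foulkes polynomial; see \cite{BMP} for type $A$, and \cite{CKL,GILL} for Borel subalgebras in other classical types. We know of no subtraction-free formula for the modules $A_{\mf q}(\la)$ of the classical real groups in general, even at $t=1$.

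The purpose of this paper is to give such a formula. We assume that $G_\R$ is of Hermitian type, which includes ${\rm SU}(p,q)$, ${\rm Sp}_{2n}(\R)$, ${\rm SO}^*(2n)$, $E_{6(-14)}$ and $E_{7(-25)}$, or that it is one of
\begin{equation}\label{eq:list}
\begin{gathered}
{\rm SL}_n(\R),\ {\rm SL}_n(\C),\ {\rm SL}_n(\mathbb H),\ {\rm SO}_0(p,q),\ {\rm SO}_n(\C),\\
{\rm Sp}(p,q),\ {\rm Sp}_{2n}(\C),\ E_{6(-26)},\ F_{4(-20)}.
\end{gathered}
\end{equation}
In each case there is a larger group $\td G$ with a parabolic subgroup whose nilradical is abelian and is isomorphic to $\mf p$, up to a trivial summand. Up to the center, $K$ is a symmetric subgroup of its Levi factor $H$ (see Section \ref{subsec:groups}). The formula involves three kinds of objects:
\begin{itemize}
\item[(1)] strictly dominant weights $\zeta$ of $H$, each having a degree $d(\zeta)$;
\item[(2)] a finite set ${\rm Path}(\zeta,x)$ of piecewise linear paths which start at $\zeta$ and stay in the dominant chamber, where $x$ is a lift of $\la+2\rho_K$ (Definition \ref{df:path});
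\item[(3)] {\em chains}, which are sequences of orbits on a flag variety, decorated by weights and related by explicit local moves (Definition \ref{df:chain}).
\end{itemize}
A path $\pi$ has an initial direction $y(\pi)$ and determines a finite multiset $E(\pi)$ of decorated $K$-orbits. We write $n(E(\pi),\mu)$ for the number of chains of type $\mu$ starting in $E(\pi)$. The number $m(\zeta,y)$ counts certain chains for the pair $(\td G,H)$, see \eqref{eq:m}. Our main result is the following.

\begin{thm}\label{thm:main}
For $G_\R$ as above and for all $\mf q$, $\la$ and $\mu$, we have
\begin{equation*}
B^{\mf q,\la}_\mu(t)=\sum_{\zeta}\ \sum_{\pi\in{\rm Path}(\zeta,x)}
m(\zeta,y(\pi))\ n(E(\pi),\mu)\ t^{d(\zeta)}.
\end{equation*}
\end{thm}

Thus $B^{\mf q,\la}_\mu(t)$ is the generating function of a finite set, and $V_\mu$ occurs in $A_{\mf q}(\la)$ if and only if this set is non-empty. The theorem does not cover the other exceptional groups, representations of spin groups which do not factor through the groups listed, or the weakly fair range of $\la$.

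The plan of the proof resembles Littlewood's restriction rule. We first expand the functions on $\mf u\cap\mf p$ in characters attached to the larger group $H$, and then restrict to $K$. The action of $H$ on $\mf p$ is classical, and is used in this way in \cite{HTW,LL,JK,Fr}. Here, however, $\mf u\cap\mf p$ is stable only under a parabolic subgroup of $H$, so Demazure atoms take the place of Schur functions. The resulting expansion (Proposition \ref{prop:Littlewood}) is a relative of the non-symmetric Cauchy identities in \cite{La,FKM}. Both steps rest on a wall-crossing rule for sheaves attached to orbits of a symmetric subgroup (Theorem \ref{thm:chains}).

Several ingredients come from earlier work. The idea of deforming a parameter towards a tempered one comes from \cite{ALTV,DV}. The classes that we deform are the twisted motivic Chern classes of Koncki and Weber \cite{KW}. Our rank one formulas are analogues of those of Lusztig and Vogan \cite{LV}, and our paths are a variant of Littelmann's \cite{Li}.

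Section \ref{sec:parameters} introduces parameters and their classes, and Section \ref{sec:chains} defines chains. Section \ref{sec:paths} contains the path formula and the Littlewood identity. We deduce Theorem \ref{thm:main} in Section \ref{sec:graded}. The proof of Theorem \ref{thm:chains} is postponed to Section \ref{sec:proof}.

\section{Orbits and parameters}\label{sec:parameters}

\subsection{Orbits}
In Sections \ref{sec:parameters}, \ref{sec:chains}, \ref{subsec:paths} and \ref{sec:proof}, $G$ is any connected complex reductive group with simply connected derived group, and $\theta$ is an involution such that $K=G^\theta$ is connected.

Let $X$ be the flag variety, $P$ the weight lattice, $P_\Q=P\otimes\Q$, and $W$ the Weyl group. The line bundle $L_\omega$ ($\omega\in P$) is normalized so that $H^0(X,L_\omega)$ has highest weight $\omega$ when $\omega$ is dominant. For a simple root $\al$, let $\pi_\al:X\to X_\al$ be the associated $\mathbb P^1$-fibration, and choose $\varpi_\al\in P$ with $\pr{\varpi_\al}{\beta}=\delta_{\al\beta}$ for all simple $\beta$. We work in the Grothendieck group of $K$-equivariant coherent sheaves on $X$, and write $\Gamma=\sum_i(-1)^iH^i(X,-)$.

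We recall the basic facts on $K$-orbits in $X$ (see \cite{RS,LV}). There are finitely many orbits. Each orbit $O$ determines an involution $\theta_O$ of $P$ preserving the roots, and the equivariant line bundles on $O$ are classified by $P/(1-\theta_O)P$. A root is called {\em real} if $\theta_O\al=-\al$, {\em imaginary} (compact or noncompact) if $\theta_O\al=\al$, and {\em complex} otherwise. For a simple root $\al$ with reflection $s$, the set $\pi_\al^{-1}\pi_\al(O)$ is as follows.
\begin{itemize}
\item[(1)] If $\al$ is compact, it is $O$.
\item[(2)] If $\al$ is complex, it consists of two orbits $O$ and $s\times O$, and $\theta_{s\times O}=s\theta_Os$. We call $\al$ a {\em complex ascent} if $\theta_O\al>0$, and a {\em complex descent} otherwise. For an ascent, $O$ meets each fiber in one point.
\item[(3)] If $\al$ is real or noncompact, it contains an open orbit $O'$, for which $\al$ is real and which omits two {\em special points} from each fiber. These points form one or two orbits $O''$, for which $\al$ is noncompact. We write $O'=c_\al O''$; then $\theta_{O'}=s\theta_{O''}$. The stabilizer of a point of $O'$ permutes the special points through the character $\al$.
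\end{itemize}
For the classical groups, all these data are given by the familiar combinatorics of involutions and clans.

An {\em inversion} of $O$ is a positive root $\beta$ with $\theta_O\beta<0$. Put
\begin{equation*}
\mf a_O=(1-\theta_O)P_\Q,\qquad
\mf a_O^+=\{\,\eta\in\mf a_O\,|\,\pr{\eta}{\beta}>0\text{ for all inversions }\beta\,\}.
\end{equation*}

\begin{df}{\rm
A {\em parameter} of {\em weight} $\nu\in P_\Q$ is a triple $p=(O,\chi,\nu)$, where $O$ is an orbit, $\chi\in P/(1-\theta_O)P$, and $\nu-\chi\in\mf a_O$. We also write $\chi$ for a lift to $P$. For $\omega\in P$ and $\eta\in\mf a_O$, put
\begin{equation*}
p\langle\omega\rangle=(O,\chi+\omega,\nu+\omega),\qquad p[\eta]=(O,\chi,\nu+\eta).
\end{equation*}
A root $\beta$ is {\em integral} for $p$ if $\pr{\nu}{\beta}\in\Z$.}
\end{df}

For a simple root $\al$, let $s\times p=(s\times O,s\chi,s\nu)$ if $\al$ is complex, and $s\times p=(O,s\chi+\al,s\nu)$ if $\al$ is real. With $a=\pr{\nu}{\al}$, we define a formal sum of parameters of weight $s\nu$ by
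\begin{equation}\label{eq:U}
U_\al p=
\begin{cases}
s\times p+p\langle-a\al\rangle, & \text{$\al$ an integral complex ascent},\\
s\times p, & \text{$\al$ a non-integral complex ascent},\\
s\times p, & \text{$\al$ real and $\pr{\nu-\chi}{\al}\in(0,1]+2\Z$},\\
p\langle-a\al\rangle+\sum_{\chi'}(c_\al O,\chi',s\nu), & \text{$\al$ noncompact},\\
0, & \text{otherwise}.
\end{cases}
\end{equation}
Here $\chi'$ runs over the distinct classes of $\chi$ and $\chi+\al$ for the orbit $c_\al O$. All operations on parameters are extended additively to formal sums.

\subsection{Twisted classes}
A {\em twisted variety} of weight $\nu\in P_\Q$ consists of a smooth quasi-projective $K$-variety $Z$ of pure dimension $d$, an equivariant map $f:Z\to X$, an equivariant line bundle $\mc L$ on $Z$, and a nowhere vanishing invariant section $\sigma$ of $f^*L_{r\nu}\otimes\mc L^{-r}$, for some $r>0$ with $r\nu\in P$.

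Choose a {\em good compactification} $\ov Z$, that is, a smooth projective equivariant one to which $f$ extends and whose boundary $F$ has simple normal crossings. Extend $\mc L$ to $\ov Z$, and let $\Delta=\frac1r{\rm div}(\sigma)$. The bundle $\mc L(\lceil\Delta\rceil)$ does not depend on the extension. We put
\begin{equation}\label{eq:M}
\begin{split}
M(Z)&=\sum_{k}(-q)^{d-k}\,Rf_*\big(\Omega^k_{\ov Z}(\log F)(-F)\otimes\mc L(\lceil\Delta\rceil)\big),\\
S(Z)&=M(Z)|_{q=0}=Rf_*\big(\omega_{\ov Z}\otimes\mc L(\lceil\Delta\rceil)\big).
\end{split}
\end{equation}
By \cite[\S4]{KW}, these classes do not depend on $\ov Z$, and this holds equivariantly for any linear algebraic group. We use two further properties.
\begin{itemize}
\item[(A)] Let $C\subset Z$ be a smooth $K$-stable divisor. Then $M(Z)=M(Z\setminus C)-qM(C)$. If, in the formula for $M(Z\setminus C)$, the coefficient of the smooth divisor $\ov C$ in $\lceil\Delta\rceil$ is raised from $0$ to $1$, then the class increases by $(1-q)M(C)$.
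\item[(B)] Let $\widehat Z\to Z$ be an equivariant \'etale double cover, with direct image $\mc O\oplus\mc N$ of the structure sheaf. Then the two eigencomponents of $M(\widehat Z)$ under the covering involution are the classes of $(Z,\mc L)$ and $(Z,\mc L\otimes\mc N)$.
\end{itemize}
Property (A) follows from the restriction and residue sequences for logarithmic forms. For (B), blow up $\ov Z$ until the branch divisor is smooth. The normalized cover is then a good compactification, and its logarithmic forms are pulled back from $\ov Z$. If a branch component has equation $u^2$ and coefficient $c$ in $\Delta$, the even and odd parts of $u^{1-\lceil 2c\rceil}\mc O$ are generated by $(u^2)^{1-\lceil c\rceil}$ and $u(u^2)^{1-\lceil c+1/2\rceil}$. This gives (B).

A parameter $p$ defines a twisted variety with $Z=O$ and $\mc L=L_\chi$, since $\sigma$ exists and is unique up to a scalar. We denote its classes by $M(p)$ and $S(p)$. Clearly $M(p\langle\omega\rangle)=L_\omega M(p)$.

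\subsection{Rank one formulas}
Fix a simple root $\al$, and write $s=s_\al$ and $\varpi=\varpi_\al$. Let $D=D_\al=\pi_\al^*R\pi_{\al*}$ be the Demazure operator. For $k\in\Z$, put
\begin{equation*}
C_k=L_{k(\al-\varpi)}DL_{k\varpi},\qquad \Theta_k=L_{-\al}C_k-qC_{k-1}.
\end{equation*}
For $\nu\in P_\Q$ and $a=\pr{\nu}{\al}$, define $\sT_{\al,\nu}=\Theta_{\lceil-a\rceil}$ and $\sU_{\al,\nu}=\Theta_{\lfloor-a\rfloor+1}$. These operators satisfy
\begin{equation}\label{eq:relations}
\begin{gathered}
\sT_{\al,\nu+\omega}L_\omega=L_{s\omega}\sT_{\al,\nu}\quad(\omega\in P),\qquad
\sU_{\al,s\nu}\sT_{\al,\nu}=q,\\
\sU_{\al,\nu}=\sT_{\al,\nu}\quad(a\notin\Z),\qquad
\sU_{\al,\nu}=\sT_{\al,\nu}+(1-q)L_{-a\al}\quad(a\in\Z).
\end{gathered}
\end{equation}
The first relation holds by the projection formula, also for $\sU$, and it reduces the others to $0\le a<1$. These follow from $C_{-1}=D-1$, $L_{-\al}C_1=L_{-\al}D+1$, $D^2=D$ and $DL_{-\al}D=-D$. At $q=0$ we have
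\begin{equation}\label{eq:Theta}
\Theta_0=L_{-\al}D=L_{-\varpi}(D-1)L_\varpi,\qquad \Theta_1=L_{-\varpi}DL_\varpi.
\end{equation}

Let $Z$ be a twisted variety of weight $\nu$. Let $Z^\al$ be the set of pairs $(z,b)\in Z\times_{X_\al}X$ with $b\ne f(z)$, mapping to $X$ by $b$. The diagonal $\delta$ of $X\times_{X_\al}X$ has class $L_\varpi\boxtimes L_{\al-\varpi}$. Hence, multiplying $\sigma$ by the $(-ra)$-th power of an equation of $\delta$, we make $Z^\al$ a twisted variety of weight $s\nu$.

\begin{lem}\label{lem:convolution}
We have $M(Z^\al)=\sT_{\al,\nu}M(Z)$.
\end{lem}
\pf The $\mathbb P^1$-bundle $\ov Z\times_{X_\al}X$ is a good compactification of $Z^\al$. Its divisor $\Delta$ is the pullback of that of $\ov Z$, minus $a\delta$. The relative logarithmic forms contribute the factor $L_{-\al}-q\mc O(-\delta)$, where $L_{-\al}$ is pulled back by $b$. By base change, the transform with kernel $\mc O(k\delta)$ is $C_k$.
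\qed

\begin{prop}\label{prop:rank one}
Let $p=(O,\chi,\nu)$ be a parameter.
\begin{itemize}
\item[(1)] If $\al$ is a complex ascent, then $\sT_{\al,\nu}M(p)=M(s\times p)$. If $\al$ is a complex descent, then $\sU_{\al,\nu}M(p)=qM(s\times p)$.
\item[(2)] If $\al$ is real and non-integral, then $\sT_{\al,\nu}M(p)=q^eM(s\times p)$, where $e=0$ if $\pr{\nu-\chi}{\al}\in(0,1)+2\Z$, and $e=1$ otherwise.
\item[(3)] In all cases $\sU_{\al,\nu}S(p)=S(U_\al p)$ at $q=0$.
\end{itemize}
\end{prop}
\pf For an ascent we have $O^\al\cong s\times O$. So (1), and (3) for complex roots, follow from Lemma \ref{lem:convolution} and \eqref{eq:relations}.

Suppose that $\al$ is imaginary. Then $a\in\Z$, and after a translation we may assume $a=0$. If $\al$ is compact, then $S(p)$ is $L_{-\al}$ times a class pulled back from $X_\al$, so $\Theta_1$ kills it at $q=0$. If $\al$ is noncompact, remove from $O^\al$ the divisor on which $b$ is special; by (A), this does not change $S$. What remains is an \'etale cover of $c_\al O$. It has degree one if $\al$ is trivial on the stabilizer, and otherwise it is the double cover with $\mc N=L_\al$. Now apply (B) and \eqref{eq:relations}.

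Suppose that $\al$ is real. After a translation, and a change of the lift of $\chi$, we may assume $\chi=0$ and $0<a\le2$. The section $\sigma^{1/r}$ has order $a/2$ at the special points of a fiber. Let $C\subset O^\al$ be the divisor on which $b$ is special. It is a $\C^*$-bundle over the special orbits, and $\Delta$ has coefficients $a/2$ and $-a/2$ at the two ends. Complete it to a $\mathbb P^1$-bundle. If $a<2$, all bundles in \eqref{eq:M} are filtered by bundles of fiber degree $-1$, so $M(C)=0$. For $a=2$ we only need $q=0$. In either case we may replace $O^\al$ by $O^\al\setminus C$.

Let $\widehat O\to O$ be the double cover which orders the special points; it has $\mc N=L_\al$. Let $u$ be the coordinate of $z$ in which the special points are $0,\infty$ and $b$ is $1$. Then $O^\al\setminus C$ is the quotient of $\widehat O\times(\mathbb P^1\setminus\{0,1,\infty\})$ by the involution which acts on the second factor by $u\mapsto u^{-1}$. Its twisting section is that of $(O,0,s\nu)$ times $(u/(u-1)^2)^{a/2}$, since the ratio is $K$-invariant and has these orders in $u$. We may therefore use the product compactification. The second factor contributes
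\begin{equation*}
\Gamma\big(\omega_{\mathbb P^1}(A)\big)-q\,\Gamma\big(\mc O(A-[0]-[1]-[\infty])\big),\quad
A=\lceil \tfrac a2\rceil([0]+[\infty])+\lceil-a\rceil[1],
\end{equation*}
as a virtual representation of the involution.

For $0<a<1$ this is the sign character, spanned by $du/u$. For $1<a<2$ it is $q$ times the sign character, dual to $du/(u-1)^2$. By (B), this proves (2). At $q=0$, it is zero for $a=1$, and minus the trivial character for $a=2$. In these two cases we add $S(p\langle-a\al\rangle)$ according to \eqref{eq:relations}, and obtain $S(s\times p)$ and $0$, respectively. This proves (3).
\qed

\section{Wall-crossing algorithm}\label{sec:chains}

In this section we give a rule for the $K$-types of $\Gamma(S(p))$. The rule moves the weight of $p$ along a segment, and records the parameters which split off when a wall is crossed.

\subsection{Descendants}
Call $p$ {\em subgeneric} if at most one positive real root is integral for $p$. We fix an order on the simple roots, and use it to make the choices below. If $O$ has no complex descent, then its real roots are generated by the real simple roots (see Section \ref{subsec:compact}).

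\begin{df}\label{df:descendant}{\rm
For a subgeneric parameter $p=(O,\chi,\nu)$, we define a formal sum $\partial p$ of parameters of weight $\nu$ as follows, with $\partial0=0$.
\begin{itemize}
\item[(1)] Suppose that $O$ has no complex descent. If no real root is integral, put $\partial p=0$. Otherwise let $\beta$ be the integral positive real root.
\begin{itemize}
\item[(a)] If $\beta$ is simple and $\pr{\nu-\chi}{\beta}$ is odd, put $\partial p=0$.
\item[(b)] If $\beta$ is simple and $\pr{\nu-\chi}{\beta}$ is even, choose the lift $\chi$ for which this number is zero. Put $\partial p=\sum(O'',\chi,\nu)$, summed over the orbits with $c_\beta O''=O$.
\item[(c)] If $\beta$ is not simple, choose a simple root $\al$ with $\pr{\beta}{\al}>0$. Put $\partial p=s_\al\times\partial(U_\al p)$.
\end{itemize}
\item[(2)] Otherwise choose a complex descent $\al$, let $p'=s_\al\times p$, and define $\partial p$ by
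$$p+\partial p=U_\al(p'+\partial p').$$
\end{itemize}}
\end{df}

In (c), the root $\al$ is real and non-integral, and $U_\al p$ is either zero or a parameter whose integral real root has smaller height. Moreover, $\al$ is a complex descent for every term of $\partial(U_\al p)$. In (2), $p$ is a term of $U_\al p'$, so no subtraction is involved. By induction, the terms of $\partial p$ lie on orbits of smaller dimension than $O$, and $\partial p=0$ if no inversion is integral.

\subsection{Chains}
Fix an integer $h\ge2$ which is larger than the height of every coroot. We call $p$ {\em almost dominant} if $\pr{\nu}{\al}>1-1/h$ for all simple $\al$. A simple root is {\em active} for $p$ if it is a complex descent, or if it is real and $\pr{\chi}{\al}$ is odd. An almost dominant $p$ is {\em terminal} if one of the following holds:
\begin{itemize}
\item[(T1)] $\pr{\nu}{\al}\le1$ for some active root $\al$;
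\item[(T2)] there is no active root, and $\pr{\nu}{\al}\le 1$ for all real simple roots $\al$.
\end{itemize}
In case (T2), let $J$ be the set of real simple roots, and choose the lift $\chi$ orthogonal to $J$. The image $C$ of $O$ in the partial flag variety $X_J$ is a closed orbit. The {\em type} of $p$ is the weight of $\omega_C\otimes L_\chi$ at the point of $C$ fixed by the negative Borel subgroup of $K$. In other words, it is the restriction of $\chi$ minus the sum of the tangent weights of $C$.

\begin{lem}\label{lem:target}
Let $p$ be almost dominant and not terminal. There exists $\eta\in\mf a_O^+$ such that $p[-\eta]$ is terminal and $p[-a\eta]$ is subgeneric for $0<a\le1$.
\end{lem}
\pf For a simple inversion $\al$, put $\eta_\al=(1-\theta_O)\varpi_\al$. It is non-negative on all inversions and positive on $\al$. It is non-positive on every other simple root which is real or is not an inversion.

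If there is an active root $\al$, move $\nu$ in the direction $-\eta_\al$ until the first time that some active root takes the value $1-1/(2h)$. The values of the inactive roots do not decrease. If there is no active root, subtract positive multiples of the $\eta_\al$, for $\al$ real and simple, so that all these roots take values in $(1-1/h,1)$. In both cases the resulting strict inequalities survive the subtraction of a small element of $\mf a_O^+$. The weights which are not subgeneric lie in a locally finite union of affine subspaces of codimension two. A generic choice of the small element makes the half-open segment avoid them.
\qed\vskip 2mm

For each such $p$ we fix one $\eta$. We put $p^\flat=p[-\eta]$, and call $\{\,p[-a\eta]\,|\,0<a\le1\,\}$ the {\em segment} of $p$. If $p$ is terminal, we put $p^\flat=p$ and let the segment be empty. All parameters on a segment are almost dominant, by convexity.

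\begin{df}\label{df:chain}{\rm
A {\em chain} starting at an almost dominant parameter $p$ is a sequence
$$p=p_0,\ p_0',\ p_1,\ p_1',\ \dots,\ p_r\qquad(r\ge0),$$
where $p_i'$ lies on the segment of $p_i$, and $p_{i+1}$ is a term of $\partial p_i'$, counted with multiplicity. It has {\em type $\mu$} if $p_r^\flat$ satisfies (T2) and has type $\mu$. For a dominant weight $\mu$ of $K$, we let $n(p,\mu)$ be the number of chains of type $\mu$ starting at $p$.}
\end{df}

The number of chains is finite, because a segment has only finitely many points with an integral inversion and the dimension of the orbit drops at each step.

\begin{thm}\label{thm:chains}
For an almost dominant parameter $p$, we have
$$\Gamma(S(p))=\sum_\mu n(p,\mu)\,V_\mu .$$
In particular, $n(p,\mu)$ does not depend on the choices made.
\end{thm}

The proof is given in Section \ref{sec:proof}.

\begin{ex}{\rm
Let $(G,K)=({\rm SL}_3,{\rm SO}_3)$, and write weights in the basis of fundamental weights. Let $O$ be the open orbit and $\chi=\nu=(3,3)$, so that $S(p)=L_{(1,1)}$. Take $p^\flat$ of weight $(1-\epsilon,3-\epsilon)$. The segment meets four walls. Only the one with $\nu_1=1$ contributes, and it gives a parameter on an orbit of codimension one.

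For this parameter $\al_2$ is a complex descent. We lower $\nu_2$ to just below $1$, and the walls $\nu_2=2$ and $\nu_2=1$ each give a parameter on the closed orbit. Their types are $2$ and $1$. This recovers the decomposition $8=5+3$ of the adjoint representation.}
\end{ex}

\section{Paths and a Littlewood identity}\label{sec:paths}

Throughout this section we put $q=0$.

\subsection{Paths}\label{subsec:paths}
Let $Q$ be a closed $K$-orbit and let $o=(Q,0,0)$, so that $S(o)=\omega_Q$. Let $x\in P$ be dominant, and let $J$ be the set of simple roots orthogonal to $x$. We call $x$ {\em admissible} if the roots in $J$ lie in distinct $\theta$-stable simple factors of $G$ and none of them is compact for $Q$. We assume this in the present subsection.

Write each $y\in W$ as $y=y'v$, where $v\in W_J$ and $y'$ is minimal in its coset. Fix a reduced word $y=s_1\cdots s_l$ which ends with a word for $v$. Let $\al_i$ be the simple root of $s_i$, and put $\beta_i=s_l\cdots s_{i+1}\al_i$. For $0<a<1$ and $z\ne y$, we write $y\xrightarrow{a}z$ if there is a sequence $z_{l+1}=1,z_l,\dots,z_1=z$ such that, for each $i$,
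\begin{itemize}
\item[(1)] $s_iz_{i+1}>z_{i+1}$ and $z_i\in\{s_iz_{i+1},z_{i+1}\}$;
\item[(2)] $z_i=z_{i+1}$ only if $a\pr{x}{\beta_i}$ is a positive integer.
\end{itemize}
The sequence is determined by $z$. It is a positive subexpression in the sense of \cite{MR}.

\begin{df}\label{df:path}{\rm
Let $\zeta\in P$ be strictly dominant. Given
\begin{equation*}
y_0\xrightarrow{a_1}y_1\xrightarrow{a_2}\cdots\xrightarrow{a_r}y_r,\qquad 0=a_0<a_1<\dots<a_r<a_{r+1}=1,
\end{equation*}
let $\pi:[0,1]\to P\otimes\R$ start at $\zeta$ and have velocity $y_ix$ on $[a_i,a_{i+1}]$. We define ${\rm Path}(\zeta,x)$ to be the set of these data such that $\pr{\pi(a)}{\al}\ge1$ for all $a$ and all simple $\al$. Put $y(\pi)=y_0$ and, writing $y_r=y'v$,
\begin{equation*}
E(\pi)=\Big(U_{y'}\prod_{\al\in J,\ s_\al\le v}(U_\al-1)\ o\Big)\langle\pi(1)\rangle .
\end{equation*}
Here $U_{y'}$ is the product of the $U_\al$ along the chosen word.}
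\end{df}

Each $\al\in J$ is noncompact or a complex ascent, and it remains so after the operators for the other factors have been applied. So $U_\al-1$ only deletes the term $p\langle0\rangle$ in \eqref{eq:U}, and $E(\pi)$ is a multiset of parameters. The next proof shows that $\pi(1)\in P$. Its elements are almost dominant.

For $y=s_1\cdots s_l$ reduced, let $\sT_{y,\nu}=\sT_{\al_1,s_2\cdots s_l\nu}\cdots\sT_{\al_l,\nu}$. This operator does not depend on the reduced word. Indeed, apply Proposition \ref{prop:rank one}(1) to $G\times G$ with the involution which exchanges the factors. It shows that the kernel of $\sT_{y,\nu}$, multiplied by the canonical bundle of the first factor, is the class $S$ of the parameter $(O_y,0,(-\nu,y\nu))$, where $O_y$ is the orbit indexed by $y$.

\begin{prop}\label{prop:paths}
For $\zeta$ strictly dominant and $y\in W$, we have
\begin{equation*}
\Gamma\big(L_\zeta\,\sT_{y,0}\,L_x\,\omega_Q\big)=\sum_{\pi\in{\rm Path}(\zeta,x),\ y(\pi)=y}\Gamma\big(S(E(\pi))\big).
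\end{equation*}
\end{prop}
\pf For $0\le a<1$ and $\nu$ with $\nu+(1-a)yx\in P$, put
\begin{equation*}
A(y,a,\nu)=L_{\nu+(1-a)yx}\,\sT_{y,-(1-a)x}\,\omega_Q .
\end{equation*}
By \eqref{eq:relations}, the left-hand side is $\Gamma(A(y,0,\zeta))$. Let $a$ increase while $\nu$ moves with velocity $yx$. The line bundle in front does not change, and the $i$-th letter of $y$ acts by $\Theta_k$ with $k=\lceil(1-a)\pr{x}{\beta_i}\rceil$. Hence the class just before time $a$ is obtained from $A(y,a,\nu)$ by replacing $\sT$ by $\sU$ at all letters of $y'$.

Expand this product from right to left, using \eqref{eq:relations}. Up to translations by $P$, the operator $\sU_{\al_i}$ sends $\sT_z$ to zero if $s_iz<z$. If $s_iz>z$, it sends $\sT_z$ to $\sT_{s_iz}$, plus $\sT_z$ when $a\pr{x}{\beta_i}\in\Z$. Every term of the expansion has the same final weight $\nu$. So the class just before time $a$ equals
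\begin{equation*}
A(y,a,\nu)+\sum_{y\xrightarrow{a}z}A(z,a,\nu).
\end{equation*}
We continue in the same way with each term.

Suppose that at some time $a<1$ a term has $\pr{\nu}{\al}=1$ and $\pr{yx}{\al}<0$ for a simple root $\al$. Then $s_\al y<y$, so $A(y,a,\nu)$ lies in the image of $\sT_{\al,s_\al\nu}=\Theta_1$. By \eqref{eq:Theta}, it is a class pulled back from $X_\al$ times $L_{-\varpi_\al}$, and $\Gamma$ kills it. Discarding these terms leaves exactly the paths in ${\rm Path}(\zeta,x)$.

Finally, for $a$ close to $1$, the letters of $y'$ act by $\Theta_1=\sU_{\al,0}$ and those of $v$ act by $\Theta_0=\sU_{\al,0}-1$. By Proposition \ref{prop:rank one}(3), the term attached to $\pi$ is then $S(E(\pi))$.
\qed

\subsection{Littlewood identity}\label{subsec:Littlewood}
Let $\td G$ be simply connected and semisimple. Consider a parabolic subgroup with Levi factor $H$ and abelian nilradical $\mf n$, obtained by removing one node from each simple factor. We choose positive roots so that the roots of $\mf n$ are positive. Let $\varpi$ be the sum of the fundamental weights of the removed nodes, and let ${\bf z}$ be the central element of ${\rm Lie}(H)$ which acts on $\mf n$ by $1$. The group $H$ is the fixed group of the involution ${\rm Ad}\exp(\pi i{\bf z})$. So Sections \ref{sec:parameters} and \ref{sec:chains} apply to the pair $(\td G,H)$.

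In this subsection $W$, $w_0$, dominance and Demazure operators refer to $H$. We identify the $H$-equivariant Grothendieck group of its flag variety $X_H$ with $\Z[P]$. Put $\ov D_\al=D_\al-1$ and $\zeta^*=-w_0\zeta$, and fix $\rho\in P$ with $\pr{\rho}{\al}=1$ for all simple roots of $H$.

Let $N\subset\mf n$ be a subspace stable under the negative Borel subgroup $B^-$ of $H$. Put
\begin{equation*}
F_N=\prod_\beta\frac{e^\beta}{1-te^\beta},\qquad d(\zeta)=-\langle\zeta,{\bf z}\rangle-\dim N,
\end{equation*}
where $\beta$ runs over the weights of $N^*$. Thus $F_N$ is the graded character of $H^0(N,\omega_N)$.

Let $\td X$ be the flag variety of $\td G$. The map $(u,b)\mapsto\exp(u)b$ identifies $\mf n\times X_H$ with the open subset $\td X^\circ$ on which the highest weight vector $\phi\in H^0(\td X,L_\varpi)$ does not vanish. On $\td X^\circ$ each $L_\omega$ is pulled back from $X_H$. The variety $Z_N=H\times^{B^-}N$ is smooth, irreducible and closed in $\td X^\circ$. Let $O_N$ be its dense $H$-orbit, and put $o_N=(O_N,0,0)$. See \cite{Pa} for an explicit description of this orbit in terms of roots.

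Let $\zeta$ be strictly dominant for $H$, with $d(\zeta)\ge0$. Choose $k_0\ge0$ such that $\zeta^*+k_0\varpi$ is strictly dominant for $\td G$, and let $k=k_0+d(\zeta)+\dim N+1$. For $y\in W$ we define
\begin{equation}\label{eq:m}
m(\zeta,y)=n\big((U_{w_0y}\,o_N)\langle\zeta^*+k\varpi\rangle,\ k\varpi\big),
\end{equation}
where $U_{w_0y}$ is taken along a reduced word, and the chains are those of $(\td G,H)$.

\begin{prop}\label{prop:Littlewood}
We have
\begin{equation*}
F_N=\sum_{\zeta}\sum_{y\in W}m(\zeta,y)\ t^{d(\zeta)}\ e^{\rho}\,\ov D_{y^{-1}}e^{\zeta-\rho},
\end{equation*}
where $\zeta$ runs over the strictly dominant weights with $d(\zeta)\ge 0$.
\end{prop}
\pf {\em Step 1.} For $\gamma$ dominant and $w$ minimal in its coset modulo the stabilizer of $\gamma$, let $\kappa_{w\gamma}=D_we^\gamma$ and $\ov\kappa_{w\gamma}=\ov D_we^\gamma$. Recall that $\ov D_we^\gamma=0$ for the other $w$, and that the $\ov\kappa_\eta$ form a basis of $\Z[P]$. Let $(f,g)$ be the multiplicity of the trivial representation in $\Gamma(fg)$. It is the constant term of $fg\prod_{\al>0}(1-e^\al)$, and the $D_\al$ are self-adjoint for it. We use the duality
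\begin{equation}\label{eq:duality}
(\kappa_\eta,\ov\kappa_{\eta'})=\delta_{\eta+\eta',0},
\end{equation}
which goes back to van der Kallen \cite{vdK}. Here is a short proof.

The element $\ov D_\al\kappa_\eta$ is $\kappa_{s_\al\eta}-\kappa_\eta$ if $\pr{\eta}{\al}>0$, and zero otherwise. So adjunction and induction reduce \eqref{eq:duality} to the case where $\eta'=\gamma'$ is dominant. Let $\eta=w\gamma$. Only weights of $\kappa_\eta$ of the form $-\gamma'-\beta$, with $\beta$ a sum of positive roots, contribute to $(\kappa_\eta,e^{\gamma'})$. Hence this number vanishes unless $|\gamma|\ge|\gamma'|$. By adjunction, it also vanishes unless $|\gamma'|\ge|\gamma|$. If the norms are equal, only $\beta=0$ contributes. The extremal antidominant weight $-\gamma'$ occurs in $\kappa_\eta$ exactly when $\eta=-\gamma'$, and then it occurs once.

{\em Step 2.} Apply \eqref{eq:duality} to each graded piece of $e^{-\rho}F_N$. With $\gamma=\zeta-\rho$, we may take the coefficient of $\ov D_{y^{-1}}e^\gamma$ to be
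\begin{equation}\label{eq:coefficient}
(e^{-\rho}F_N,\,D_{y^{-1}w_0}e^{\gamma^*})=(D_{w_0y}e^{-\rho}F_N,\,e^{\gamma^*}).
\end{equation}
By considering ${\bf z}$, we see that only the piece of degree $d(\zeta)$ contributes.

Let $2\rho_H$ be the sum of the positive roots of $H$, and put $\rho'=2\rho_H-\rho$. The direct image of $\omega_{Z_N}$ on $X_H$ is $e^{-2\rho_H}F_N$. We have $D_\al=L_{\rho'}\sU_{\al,0}L_{-\rho'}$ by \eqref{eq:Theta}, and $\gamma^*+\rho'=\zeta^*$. Since $Z_N$ is smooth, $S(o_N)$ restricts to $\omega_{Z_N}$ on $\td X^\circ$. By Proposition \ref{prop:rank one}(3), the coefficient in \eqref{eq:coefficient} is therefore
\begin{equation}\label{eq:open}
\sum_{p\in U_{w_0y}o_N}\ \sum_i(-1)^i\dim H^i\big(\td X^\circ,\,S(p)\otimes L_{\zeta^*}\big)^H .
\end{equation}

{\em Step 3.} Fix $p=(O,\chi,0)$ in this sum; then $O\subset\td X^\circ$. For $j\ge k_0$, the class $S(p)\otimes L_{\zeta^*+j\varpi}$ has no higher cohomology on $\td X$, by the Kawamata--Viehweg vanishing theorem applied to \eqref{eq:M}. Passing to the limit under multiplication by $\phi$, we see that only $i=0$ contributes to \eqref{eq:open}. Multiplication by $\phi^{-k}$ embeds the semi-invariants of weight $k\varpi$ in $H^0(\td X,S(p)\otimes L_{\zeta^*+k\varpi})$ into the invariants in \eqref{eq:open}. By Theorem \ref{thm:chains}, it remains to show that this map is onto.

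Give $L_\chi|_O$ the metric for which $\sigma$ has norm one. The rounding in \eqref{eq:M} says that the sections of $S(p)$ are the $L_\chi$-valued top forms on $O$ which are locally square integrable on $\td X$. Let $\psi$ be an invariant section over $\td X^\circ$, and give $L_{\zeta^*}$ a metric pulled back from $X_H$. The measure $|\psi|^2$ is finite on $\{|u|\le1\}$. By invariance under ${\bf z}$, it is homogeneous in $u$ of degree $2c$, where $c=d(\zeta)+\dim N$.

For a dominant weight $\omega$ of $\td G$, a smooth metric on $L_\omega$ over $\td X$ is obtained by dividing by $\|gv\|$, where $v$ is a lowest weight vector of the dual module. For $g_0\in H$ we have $\|\exp(u)g_0v\|\ge\|g_0v\|$. For $\omega=\varpi$, the ratio of the two sides is at least a constant times $(1+|u|^2)^{1/2}$. Hence $|\psi\phi^k|^2$ is bounded by a constant times $(1+|u|^2)^{k_0-k}|\psi|^2$. This is integrable because $k-k_0>c$. So $\psi\phi^k$ is a section over $\td X$.
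\qed

\begin{ex}\label{ex:2x2}{\rm
Let $\td G={\rm SL}_4$, let $\mf n$ be the space of $2\times2$ matrices, and let $N$ be the $B^-$-stable hyperplane. On ${\rm SL}_2\times{\rm SL}_2$ the weights of $N^*$ are $(1,1)$, $(1,-1)$ and $(-1,1)$. Let $\chi_j$ be the character of ${\rm SL}_2$ with highest weight $j$, with $\chi_{-1}=0$. Then $e^\rho\ov De^{j-\rho}=\chi_{j-2}$, and the identity takes the form
\begin{equation*}
F_N=\frac1{1-t^2}\sum_{j\ge1}t^{j-1}\big(e^{j}\boxtimes e^{j}+\chi_{j-2}\boxtimes e^{j}+e^{j}\boxtimes\chi_{j-2}\big).
\end{equation*}}
\end{ex}

\section{Graded multiplicities}\label{sec:graded}

\subsection{The larger group}\label{subsec:groups}
We return to the group $G_\R$ of Theorem \ref{thm:main}. We attach to it a pair $(\td G,H)$ as in Section \ref{subsec:Littlewood}, and a connected subgroup $G\subset H$ containing the derived group of $H$. The group $G$ has an involution $\theta$ with $G^\theta=K$, and $\mf n$ is isomorphic to $\mf p$ or $\mf p\oplus\C$ as a $K$-module.

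Suppose first that $G_\R$ is of Hermitian type. Passing to a cover, we may assume that its complexification $G_\C$ is simply connected. We take $\td G=G_\C\times G_\C$ and $G=H=K\times K$, with $\mf n=\mf p_+\oplus\mf p_-$, and we let $\theta$ exchange the factors. For the groups in \eqref{eq:list}, $G$ is the derived group of $H$, and the data are as follows.
\begin{equation*}
\renewcommand{\arraystretch}{1.15}
\begin{array}{c|c|c|c|c}
G_\R & K & G & \mf n & \td G\\ \hline
{\rm SL}_n(\R) & {\rm SO}_n & {\rm SL}_n & S^2\C^n & {\rm Sp}_{2n}\\
{\rm SL}_n(\C) & {\rm SL}_n & {\rm SL}_n\times{\rm SL}_n & \C^n\otimes(\C^n)^* & {\rm SL}_{2n}\\
{\rm SL}_n(\mathbb H) & {\rm Sp}_{2n} & {\rm SL}_{2n} & \Lambda^2\C^{2n} & {\rm Spin}_{4n}\\
{\rm SO}_0(p,q) & {\rm SO}_p\times{\rm SO}_q & {\rm SL}_p\times{\rm SL}_q & \C^p\otimes\C^q & {\rm SL}_{p+q}\\
{\rm SO}_n(\C) & {\rm SO}_n & {\rm SL}_n & \Lambda^2\C^n & {\rm Spin}_{2n}\\
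{\rm Sp}(p,q) & {\rm Sp}_{2p}\times{\rm Sp}_{2q} & {\rm SL}_{2p}\times{\rm SL}_{2q} & \C^{2p}\otimes\C^{2q} & {\rm SL}_{2p+2q}\\
{\rm Sp}_{2n}(\C) & {\rm Sp}_{2n} & {\rm SL}_{2n} & S^2\C^{2n} & {\rm Sp}_{4n}\\
E_{6(-26)} & F_4 & E_6 & \C^{27} & E_7\\
F_{4(-20)} & {\rm Spin}_9 & {\rm Spin}_{10} & \C^{16} & E_6
\end{array}
\end{equation*}
The groups $G$ and $H$ have the same flag variety $X$ and the same Weyl group. We restrict weights from $H$ to $G$ without changing the notation.

\begin{lem}\label{lem:Borel}
There is a $\theta$-stable Borel subgroup of $G$, compatible with the positive roots of $K$, with the following properties.
\begin{itemize}
\item[(1)] There is a $B^-$-stable subspace $N\subset\mf n$ such that $N^*$ has the same $T$-weights as $\mf u\cap\mf p$.
\item[(2)] The weight $\la+2\rho_K$ has an admissible lift $x$ to $G$, with respect to the closed orbit $Q$ of this Borel subgroup.
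\end{itemize}
\end{lem}
\pf Let $\xi$ be a rational cocharacter of $T$ defining $\mf q$. Identify weights and cocharacters by the Killing form of $\mf g$. For $\epsilon>0$ the element $\la+\epsilon\xi$ also defines $\mf q$, and it is dominant for $K$.

For the pairs $(G,K)$ above, every simple root of a compatible Borel subgroup restricts to a positive multiple of a positive root of $K$, with one exception. A factor $({\rm SL}_{2n},{\rm SO}_{2n})$ has a noncompact simple root which restricts to $\pm2\varepsilon_n$. This root is orthogonal to $\rho_K$, and both signs occur, for two different Borel subgroups. We choose the signs so that $\la+\epsilon\xi$ is dominant for $G$ for all small $\epsilon$. Let $N$ be the sum of the weight spaces of $\mf n$ on which it is negative. Since $\mf p$ is self-dual, (1) holds.

Let $x$ be any lift of $\la+2\rho_K$, and let $\al$ be a simple root. If $\al$ is compact then $\pr{x}{\al}\ge2$, and if $\al$ is noncompact then $\pr{x}{\al}\ge0$. If $\al$ is complex, then $\langle x,\al^\vee+\theta\al^\vee\rangle\ge2$ when $\al$ and $\theta\al$ are orthogonal, because $\al^\vee+\theta\al^\vee$ is a positive coroot of $K$. They fail to be orthogonal only for the middle pair in a factor $({\rm SL}_{2n+1},{\rm SO}_{2n+1})$, and then the sum is at least $1$. By adding multiples of $(1-\theta)\varpi_\al$ to $x$, we can distribute this sum between $\al$ and $\theta\al$ at will. So we can make $x$ dominant and orthogonal to at most one simple root in each orthogonal factor, and to no other simple root. This root is not compact.
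\qed

\subsection{Proof of the main theorem}
The formula holds for every $B^-$-stable subspace.

\begin{thm}\label{thm:general}
Let $Q\subset X$ be the closed $K$-orbit of a $\theta$-stable Borel subgroup of $G$. Let $N\subset\mf n$ be $B^-$-stable, and let $x$ be admissible. Then the graded multiplicity of $V_\mu$ in $\Gamma(\omega_Q\otimes L_x\otimes F_N)$ is
\begin{equation*}
\sum_{\zeta}\ \sum_{\pi\in{\rm Path}(\zeta,x)}m(\zeta,y(\pi))\ n(E(\pi),\mu)\ t^{d(\zeta)},
\end{equation*}
where $\zeta$ runs over the strictly dominant weights of $H$ with $d(\zeta)\ge0$, and the paths and the numbers $n(E(\pi),\mu)$ are those of $(G,K)$.
\end{thm}
\pf Substitute Proposition \ref{prop:Littlewood} for $F_N$. Each power of $t$ involves only finitely many terms. We have $\Gamma(A\cdot D_\al A')=\Gamma(D_\al A\cdot A')$ for all classes $A$ and $A'$. Also $\ov D_\al=L_\rho\sT_{\al,0}L_{-\rho}$ by \eqref{eq:Theta}. Hence
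\begin{equation*}
\Gamma\big(\omega_QL_x\cdot L_\rho\,\ov D_{y^{-1}}L_{\zeta-\rho}\big)
=\Gamma\big(L_{\zeta-\rho}\,\ov D_y\,L_\rho L_x\omega_Q\big)
=\Gamma\big(L_\zeta\,\sT_{y,0}\,L_x\omega_Q\big).
\end{equation*}
Now apply Proposition \ref{prop:paths} and Theorem \ref{thm:chains}.
\qed\vskip 2mm

\noindent{\bfseries Proof of Theorem \ref{thm:main}.} Take $Q$, $N$ and $x$ as in Lemma \ref{lem:Borel}. The orbit $Q$ is the flag variety of $K$, and $\omega_Q\otimes L_x$ has weight $\la$. The restriction of $F_N$ to $T$ is $e^{2\rho(\mf u\cap\mf p)}\sum_\gamma\mc P_t(\gamma)e^\gamma$. By the Borel--Weil--Bott theorem, the graded multiplicity in Theorem \ref{thm:general} is \eqref{eq:Blattner}.
\qed

\begin{ex}{\rm
Let $G_\R={\rm SU}(2,2)$ and $\la=0$, and let $\mf q$ be the Borel subalgebra whose simple roots are all noncompact. Then $N$ is the sum of the hyperplane of Example \ref{ex:2x2} in one copy of $\mf n$ and a line in the other. Consider the first factor ${\rm SL}_2$ of $K$, embedded diagonally in ${\rm SL}_2\times{\rm SL}_2$, and take $x=(1,1)$.

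The middle term in Example \ref{ex:2x2} gives $\zeta=(j,i)$ with $j\ge2$ and $i\ge1$, and $y=s_1$. Its weights can be far from dominant, so \eqref{eq:Blattner} has cancellations. There is a single path, and it ends at $(j-1,i+1)$. The multiset $E(\pi)$ has one element on the closed orbit, of type $i+j-2$, and one on the open orbit. The chains of the latter have types $i+j-4,\ i+j-6,\dots,|i-j+2|$. These are exactly the highest weights of $V_{j-2}\otimes V_i$.}
\end{ex}

\begin{rem}{\rm
For a complex group, Theorem \ref{thm:general} gives a positive formula for the generalized Kostka--Foulkes polynomials of all $B^-$-stable subspaces, in the range where $x$ is admissible. The abelian nilradical $\mf n$ is needed only for Proposition \ref{prop:Littlewood}. An analogue of that identity for the remaining exceptional groups would be of interest.}
\end{rem}

\section{Proof of Theorem \ref{thm:chains}}\label{sec:proof}

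\subsection{Outline}
We first show that $M(p)$ does not change when the weight moves slightly in a direction of $-\mf a_O^+$. We then show that the jump of $S(p)$ in the opposite direction is $S(\partial p)$. The variable $q$ is needed in this step, because it makes the operators $\sT_{\al,\nu}$ injective. Finally we compute $\Gamma(S(p))$ for terminal $p$.

\subsection{Compactifications}\label{subsec:compact}
Suppose that $O$ has no complex descent, and let $J$ be the set of real simple roots. The root subsystem $\Phi_J$ is stable under $\theta_O$, and $\theta_O$ sends the other simple roots to positive roots outside $\Phi_J$. Hence the inversions of $O$ are the positive roots of $\Phi_J$. The parabolic subgroups of type $J$ attached to points of $O$ are therefore $\theta$-stable, and they form a closed orbit $C\subset X_J$.

The closure $Y$ of $O$ is the preimage of $C$, so it is smooth. Its fibers are flag varieties of Levi subgroups, and $O$ consists of the Borel subgroups of the Levi subgroup which are opposite to their image under $\theta$. For $\al\in J$, the generalized minor attached to $\varpi_\al$ gives an invariant section $f_\al$ of $L_{(1-\theta_O)\varpi_\al}$ on $Y$. The zero loci of the $f_\al$ cover $Y\setminus O$. The set where $f_\beta\ne0$ for all $\beta\ne\al$ is $\pi_\al^{-1}\pi_\al(O)$, and on this set $f_\al$ vanishes to order one at the special points. If $\omega\in P$ is orthogonal to $J$, then $L_{(1-\theta_O)\omega}$ is equivariantly trivial on $C$.

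It follows that, on any good compactification of $O$, the coefficient in $\Delta$ of a boundary component $F_i$ is
\begin{equation}\label{eq:Delta}
\tfrac12\sum_{\al\in J}{\rm ord}_{F_i}(f_\al)\,\pr{\nu-\chi}{\al}.
\end{equation}
The orders are non-negative and not all zero.

\begin{lem}\label{lem:semicontinuity}
Let $p$ be any parameter, let $\eta\in\mf a_O^+$, and let $\epsilon>0$ be small. Then $M(p[-\epsilon\eta])=M(p)$, and $M^*(p)=M(p[\epsilon\eta])$ does not depend on $\eta$ or $\epsilon$. If $\al$ is a complex descent, then
$$M^*(p)=\sU_{\al,s_\al\nu}M^*(s_\al\times p).$$
\end{lem}
\pf For the first two claims, it suffices to find a good compactification on which every boundary coefficient of $\Delta$ increases strictly along $\mf a_O^+$. If there is no complex descent, this follows from \eqref{eq:Delta}.

Otherwise let $\al$ be a complex descent and $O'=s_\al\times O$. The reflection $s_\al$ sends the inversions of $O'$ to inversions of $O$, so $s_\al\eta\in\mf a^+_{O'}$. By induction, $O'$ has a suitable compactification, and we take the $\mathbb P^1$-bundle over it from Lemma \ref{lem:convolution}. The coefficient of the new component $\delta$ increases at the rate $\pr{\eta}{\al}>0$.

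The last claim follows from Proposition \ref{prop:rank one}(1). Indeed $\pr{s_\al\eta}{\al}<0$, so that $\sT_{\al,s_\al\nu+\epsilon s_\al\eta}=\sU_{\al,s_\al\nu}$.
\qed

\subsection{Crossing a wall}
Write $S^*(p)=M^*(p)|_{q=0}$.

\begin{prop}\label{prop:jump}
If $p$ is subgeneric, then $S^*(p)=S(p)+S(\partial p)$.
\end{prop}
\pf By Lemma \ref{lem:semicontinuity}, Proposition \ref{prop:rank one}(3) and Definition \ref{df:descendant}(2), we may assume that $O$ has no complex descent. Fix $\chi$, and regard $M$ as a function of $\nu$. By \eqref{eq:Delta}, it is locally constant off a locally finite set of hyperplanes. The normal of each of them is a non-negative combination of the coroots $\al^\vee$ with $\al\in J$.

{\em Step 1.} Let $\al\in J$. Choose a good compactification which contains $\pi_\al^{-1}\pi_\al(O)$, and in which the closures of the special orbits are disjoint. Any other boundary component has ${\rm ord}(f_\beta)>0$ for some $\beta\ne\al$. Consider a generic point of a hyperplane $\pr{\nu}{\al}={\rm const}$. Near it, only the coefficients of the special orbits can cross an integer, and they are equal to $\frac12\pr{\nu-\chi}{\al}$.

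So $M$ does not jump there unless $\pr{\nu-\chi}{\al}$ is an even integer. In that case, choose the lift $\chi$ for which it is zero. By (A), the jump is
\begin{equation}\label{eq:simple jump}
(1-q)\sum_{c_\al O''=O}M(O'',\chi,\nu).
\end{equation}

{\em Step 2.} We claim that $M$ jumps only across hyperplanes $\pr{\nu}{\beta}\in\Z$ with $\beta$ real. Suppose that it jumps at a generic point of a hyperplane, with normal $\phi$. If $\al\in J$ and $\phi$ is not proportional to $\al^\vee$, then $\al$ is non-integral near this point. By Proposition \ref{prop:rank one}(2) and the injectivity of $\sT_{\al,\nu}$, the function $M(s_\al\times-)$ jumps across the reflected hyperplane. Its normal $s_\al\phi$ must have coefficients of one sign. Since only the coefficient of $\al^\vee$ has changed, they are again non-negative.

Apply these reflections along a reduced word for the longest element of $W_J$. That element makes $\phi$ negative. So at some stage the normal must be proportional to the next simple coroot, and Step 1 proves the claim. In particular, $M^*(p)=M(p)$ if no real root is integral.

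{\em Step 3.} Let $\beta$ be the integral positive real root. We show by induction on its height that
\begin{equation}\label{eq:q jump}
M^*(p)-M(p)=(1-q)\,q^{e}\sum_i M(p_i),
\end{equation}
where $e\ge0$, the $p_i$ are parameters of weight $\nu$ with involution $s_\beta\theta_O$, and the right-hand side specializes to $S(\partial p)$ at $q=0$.

Suppose that $\beta$ is simple. By Step 2, $M^*(p)$ and $M(p)$ are the values of $M$ on the two sides of the wall near $\nu$. So the jump may be computed at $\nu-\epsilon\eta$, where $\eta$ is generic in $\mf a^+_{O''}$; note that $\mf a_{O''}=\mf a_O\cap\beta^\perp$. Now \eqref{eq:q jump} follows from Step 1 and from Lemma \ref{lem:semicontinuity} applied to the terms of \eqref{eq:simple jump}.

Suppose that $\beta$ is not simple, and take $\al$ as in Definition \ref{df:descendant}(1)(c). Put $p'=s_\al\times p$ and $\beta'=s_\al\beta>0$. By Proposition \ref{prop:rank one}(2) and induction,
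\begin{equation*}
\sT_{\al,\nu}\big(M^*(p)-M(p)\big)=q^{e_0}\big(M^*(p')-M(p')\big)=(1-q)\,q^{e_0+e'}\sum_iM(p_i'),
\end{equation*}
where $e_0=0$ if $U_\al p=p'$, and $e_0=1$ if $U_\al p=0$. The involution of $p_i'$ sends $\al$ to $-\al+\pr{\al}{\beta'}\beta'$, and $\pr{\al}{\beta'}<0$. So $\al$ is a complex descent for $p_i'$. Apply $\sU_{\al,s_\al\nu}$ to both sides, and use \eqref{eq:relations} and Proposition \ref{prop:rank one}(1). After cancelling $q$, we obtain \eqref{eq:q jump} with $e=e_0+e'$ and $p_i=s_\al\times p_i'$. At $q=0$ this is Definition \ref{df:descendant}(1)(c).
\qed

\subsection{Terminal parameters}

\begin{lem}\label{lem:terminal}
Let $p$ be terminal. If $p$ satisfies {\rm (T2)} and its type $\mu$ is dominant, then $\Gamma(S(p))=V_\mu$. Otherwise $\Gamma(S(p))=0$.
\end{lem}
\pf Suppose that (T1) holds for $\al$. Then $0<\pr{\nu}{\al}\le1$, so $\sU_{\al,\nu}=L_{-\al}D_\al$ at $q=0$. We have $U_\al p=0$ by \eqref{eq:U}; in the real case this is because $\pr{\nu-\chi}{\al}\in(1,2]+2\Z$. Hence $D_\al S(p)=0$, and $\Gamma(S(p))=0$.

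Suppose that (T2) holds. Choose $\chi$ orthogonal to $J$, and let $\rho_J$ be the half sum of the positive roots of $\Phi_J$. We let $\nu$ vary in $\chi+\mf a_O$. By the choice of $h$, the weight of $p$ lies in the convex open set
\begin{equation*}
\Omega=\{\,\nu\ |\ -1<\pr{\nu-\rho_J}{\beta}<1\text{ for all }\beta\in\Phi_J\,\}.
\end{equation*}
On a wall $\beta$ inside $\Omega$, the number $\pr{\nu-\chi-\rho_J}{\beta}$ is even. This parity is preserved when $(p,\beta)$ is replaced by $(s_\al\times p,s_\al\beta)$ with $\al$ real. So the recursion in Definition \ref{df:descendant}(1) gives zero or ends in case (a), and $\partial=0$ on these walls. By Proposition \ref{prop:jump} and Lemma \ref{lem:semicontinuity}, $S$ is constant on $\Omega$.

The box $1<\pr{\nu}{\al}<2$ ($\al\in J$) meets $\Omega$. Inside this box no simple real root is integral, and $U_\al=0$ for all $\al\in J$. So $S$ is constant on the box as well. By Lemma \ref{lem:semicontinuity}, its value is the one at $\nu=\chi+2\rho_J$. There $\Delta$ is the pullback of the Cartier divisor $\sum_{\al\in J}{\rm div}(f_\al)$ on the smooth variety $Y$, and this divisor has class $L_{2\rho_J}$. Therefore
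\begin{equation*}
S(p)=\omega_Y\otimes L_{\chi+2\rho_J},
\end{equation*}
which is the pullback of $\omega_C\otimes L_\chi$ from $C$.

Return to the weight $\nu$ of $p$, and let $\nu_J$ be its projection to the span of $J$. Since $\nu-\nu_J-\chi$ lies in $\mf a_O$ and is orthogonal to $J$, a power of $L_\chi$ agrees on $C$ with a power of $L_{\nu-\nu_J}$. The weight $\nu_J$ is a non-negative combination of the roots in $J$, so $\nu-\nu_J$ is positive on every simple coroot outside $J$. Hence $L_\chi$ is ample on $C$. The lemma now follows from the Kodaira vanishing theorem and the Borel--Weil theorem.
\qed\vskip 2mm

\noindent{\bfseries Proof of Theorem \ref{thm:chains}.} Move from $p$ to $p^\flat$ along the segment of $p$. By Lemma \ref{lem:semicontinuity}, the class $S$ is piecewise constant, and at a point $p'$ of the segment it changes from $S^*(p')$ to $S(p')$. By Proposition \ref{prop:jump},
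\begin{equation*}
S(p)=S(p^\flat)+\sum_{p'}S(\partial p'),
\end{equation*}
where $p'$ runs over the segment. The terms of $\partial p'$ are almost dominant and lie on orbits of smaller dimension. Apply $\Gamma$, Lemma \ref{lem:terminal}, and induction on $\dim O$. The resulting recursion is the one which counts chains.
\qed

\end{document}
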